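\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[ruled,lined,linesnumbered]{algorithm2e}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mtp}{\mathrm{MTP}_2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vol}{\mathrm{vol}}

\title{Minimax Estimation of Totally Positive Densities\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how fast a multivariate totally positive ($\mtp$) density on $[0,1]^d$ can be estimated from $n$ samples. Optimal rates were previously known for $d=2$, for smooth densities bounded away from zero. We consider all bounded $\mtp$ densities with regular marginals, assuming neither smoothness nor log-concavity nor a known support. The minimax rate in squared Hellinger distance is $n^{-1/2}$ for $d\le4$ and $n^{-3/(d+2)}$ for $d\ge4$. For positive $\beta$-H\"older densities we find the rate for all $\beta$ and $d$. The main tool is the min-max closure of a superlevel set of the density. We also give a thresholding algorithm that attains the first rate in squared $L^2$ loss and runs in nearly linear time.
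\end{abstract}

\section{Introduction}

Suppose we observe independent random vectors $X_1,\dots,X_n$ in $[0,1]^d$ with a common unknown density $f$. If $f$ is known to lie in a class $\mathcal F$, then the benchmark for any estimator is the \emph{minimax risk}
$$R_n(\mathcal F)\,=\,\inf_{\hat f}\,\sup_{f\in\mathcal F}\,\mathbb E\,h^2(\hat f,f),\qquad h^2(f,g)=\int(\sqrt f-\sqrt g)^2 .$$
For $\beta$-H\"older densities bounded away from zero, it has order $n^{-2\beta/(2\beta+d)}$. A shape constraint can take the place of smoothness. The best understood multivariate example is log-concavity, for which the risk is $n^{-2/(d+1)}$ up to logarithms when $d\ge3$ \cite{KS,KDR}.

This paper concerns a constraint on the dependence between the coordinates. A density is \emph{multivariate totally positive of order $2$} ($\mtp$) if
\begin{equation}\label{eq:mtp}
f(x)f(y)\,\le\, f(x\wedge y)f(x\vee y)\qquad\text{for all }x,y,
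\end{equation}
where $\wedge$ and $\vee$ denote coordinatewise minimum and maximum. For positive $f$ this says that $\log f$ is supermodular. The condition comes from statistical physics \cite{FKG} and was developed in \cite{KR}. It is known as affiliation in auction theory \cite{MW}, and it plays a central role for graphical models \cite{Fallat}.

There are several nonparametric approaches to such densities. Robeva, Sturmfels, Tran and Uhler \cite{RSTU} combined \eqref{eq:mtp} with log-concavity, and proved that the maximum likelihood estimator then exists from three samples in any dimension. Zartash and Robeva \cite{ZR} proposed a totally positive kernel estimator. The work closest to ours is that of H\"utter, Mao, Rigollet and Robeva \cite{HMRR2}, who studied minimax rates for $d=2$. For positive $\beta$-H\"older densities they showed that total positivity improves the rate polynomially when $\beta<2$, with exponent $2/3$ for $1\le\beta\le2$. Their paper \cite{HMRR1} treats the related regression problem.

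The case $d\ge3$ remained open, and the planar theory does not suggest an answer. In the plane, a supermodular function is a distribution function plus univariate terms. In higher dimensions only the pairwise mixed derivatives have a sign, and this representation is lost. The classes that retain it are far smaller, and their regression rate is $n^{-2/3}$ up to logarithms in every dimension \cite{FGS}. To our knowledge, no minimax rate was known for $\mtp$ densities with $d\ge3$, nor for $\mtp$ densities of unknown support with $d\ge2$.

Every product density is $\mtp$, so some assumption on the marginals is unavoidable. We fix $d\ge2$ and $B\ge2$, and study two classes of $\mtp$ densities on $[0,1]^d$.
\begin{itemize}
\item $\M_d(B)$ consists of those with $f\le B$ whose univariate marginals $f_i$ satisfy $f_i\ge1/B$ and have total variation at most $B$. It contains all $\mtp$ copula densities bounded by $B$. Its members may be discontinuous and may vanish on large sets.
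\item $\Ho_d(\beta,B)$ consists of those with $f\ge1/B$ and $\|f\|_\beta\le B$. Here, with $k=\lceil\beta\rceil-1$, the norm $\|f\|_\beta$ is the largest among the sup-norms of the derivatives of order at most $k$ and the $(\beta-k)$-H\"older constants of those of order $k$.
\end{itemize}
Throughout, $c$ and $C$ are positive constants that depend only on $d$, $B$ and $\beta$, and $\|\cdot\|$ is the $L^2$ norm.

\medskip\noindent\textbf{Results.} Our first theorem gives the rate in the absence of smoothness.

\begin{theorem}[Bounded totally positive densities]\label{thm:main}
Let $\rho=\min\{\frac12,\frac3{d+2}\}$. For all $n\ge2$,
$$c\,n^{-\rho}\,\le\, R_n(\M_d(B))\,\le\, C\,n^{-\rho}(\log n)^C .$$
The same bounds hold for squared $L^2$ loss. For that loss, the upper bound is attained by Algorithm~\ref{alg}, which uses $O(n(\log n)^C)$ arithmetic operations.
\end{theorem}

Our second theorem solves the problem of \cite{HMRR2} for all $d$ and $\beta$. For $1\le b\le2$ we set
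$$\gamma(b)\,=\,\min\Bigl\{\frac4{d+4},\,\frac{b+2}{2b+d}\Bigr\}.$$
The minimum is the first term when $d\le4$, and the second when $d\ge4$.

\begin{theorem}[Smooth totally positive densities]\label{thm:holder}
For all $\beta>0$ and $n\ge2$ we have $\,c\,n^{-r}\le R_n(\Ho_d(\beta,B))\le C\,n^{-r}(\log n)^C$, where
$$r=\begin{cases}\min\{\,2\beta/(2\beta+1),\ \gamma(1)\,\}&\text{if }\ \beta\le1,\\ \gamma(\beta)&\text{if }\ 1\le\beta\le2,\\ 2\beta/(2\beta+d)&\text{if }\ \beta\ge2.\end{cases}$$
The same bounds hold for squared $L^2$ loss.
\end{theorem}

\begin{remark}
For Lipschitz densities, total positivity is worth a full extra derivative up to dimension four, and strictly less beyond it. For $d\ge4$, the class $\M_d(B)$ has the same rate as its positive Lipschitz members, and this rate is polynomially faster than the log-concave one. The table lists the exponents.
\begin{center}
\begin{tabular}{|l|cccccc|}\hline
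$d$&2&3&4&5&6&10\\\hline
Lipschitz&1/2&2/5&1/3&2/7&1/4&1/6\\
log-concave&2/3&1/2&2/5&1/3&2/7&2/11\\
$\Ho_d(1,B)$&2/3&4/7&1/2&3/7&3/8&1/4\\
$\M_d(B)$&1/2&1/2&1/2&3/7&3/8&1/4\\\hline
\end{tabular}
\end{center}
\end{remark}

Our starting point is the idea behind the existence theorem in \cite{RSTU}. When $f$ is bounded above, inequality \eqref{eq:mtp} carries a lower bound on $f$ from a set to its min-max closure \cite[Lemma B.5]{RSTU}, and that closure is determined by its planar projections \cite[Theorem 2.2]{RSTU}. The latter fact is due to Bergman; see \cite{BP,Topkis}. In \cite{RSTU} the set is the sample, and the conclusion is a bound on the likelihood. We apply the same reasoning to a superlevel set of the true density. This yields a region that carries almost all the mass, on which $\log f$ is controlled, and which can be cut efficiently into boxes. On each box, supermodularity forces the tensor Haar expansion to be sparse. The passage from sparsity to risk bounds is classical \cite{LeCam,Birge,DJKP}, as is the use of tensor wavelets for mixed smoothness \cite{DKT,Neumann}.

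\medskip\noindent\textbf{Organization.} Section~\ref{sec:support} describes the effective support of an $\mtp$ density. Section~\ref{sec:haar} studies Haar expansions on a single box. Section~\ref{sec:alg} combines the two and presents the algorithm. Section~\ref{sec:lower} constructs the densities that are hardest to estimate, and Section~\ref{sec:disc} lists open questions. The longer proofs are in the appendices.

\section{The effective support}\label{sec:support}

Fix $f\in\M_d(B)$ and a power of two $N\ge B$, and put $\ell=1+\log_2N$. Divide the cube into $N^d$ equal cells indexed by $[N]^d$, and let $F(x)$ be the average of $f$ over cell $x$. We regard $F$ both as an array and as a step function. We write $\Delta_iF(x)=F(x+e_i)-F(x)$. A \emph{line} is a subset of $[N]^d$ on which all coordinates but one are fixed.

We use the \emph{four functions theorem} \cite{AD}, \cite[Theorem 2.1]{KR}. It states that if nonnegative functions on $\mathbb R^d$ or on a grid satisfy $g_1(x)g_2(y)\le g_3(x\wedge y)g_4(x\vee y)$ for all $x,y$, then $\int g_1\int g_2\le\int g_3\int g_4$, for Lebesgue or counting measure. Applied to the restrictions of $f$ to four cells, it shows that $F$ satisfies \eqref{eq:mtp}.

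Let $F_i(t)$ be the mean of $F$ over the slice $\{x_i=t\}$. These numbers are averages of $f_i$ over consecutive intervals of equal length. Their total variation is therefore at most $B$, and
\begin{equation}\label{eq:marg}
1/B\le F_i(t)\le B,\qquad \sum_t|\log F_i(t+1)-\log F_i(t)|\le B^2 .
\end{equation}

\begin{definition}
Let $A=\{x\in[N]^d:F(x)\ge1/N\}$. The \emph{effective support} $L$ is the smallest set that contains $A$ and is closed under $\wedge$ and $\vee$.
\end{definition}

By \eqref{eq:marg}, the set $A$ meets every slice $\{x_i=t\}$. Hence we can define nondecreasing maps $\varphi_{ij}:[N]\to[N]$ by $\varphi_{ij}(t)=\max\{y_i:y\in A,\ y_j\le t\}$. The next statement is the form in which we use the idea of \cite{RSTU}.

\begin{proposition}\label{prop:closure}
We have $L=\{x: x_i\le\varphi_{ij}(x_j)\text{ for all }i\ne j\}$. Moreover, $F<1/N$ outside $L$, and
$$0\le\log(B/F)\le d^2\log(BN)\quad\text{on }L .$$
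\end{proposition}

\begin{proof}
The set described by the inequalities contains $A$. It is closed under $\wedge$ and $\vee$ because the $\varphi_{ij}$ are nondecreasing, so it contains $L$.

Conversely, let $x$ satisfy the inequalities. For $i\neq j$ choose $y^{ij}\in A$ with $y^{ij}_i\ge x_i$ and $y^{ij}_j\le x_j$. Choose also $y^{ii}\in A$ with $y^{ii}_i=x_i$. The point $\bigwedge_jy^{ij}$ lies below $x$ and agrees with $x$ in coordinate $i$. Thus
$$x=\bigvee_i\bigwedge_jy^{ij}\in L.$$
The function $D=\log(B/F)$ takes values in $[0,\infty]$. By \eqref{eq:mtp}, both $D(y\wedge z)$ and $D(y\vee z)$ are at most $D(y)+D(z)$. Since $D\le\log(BN)$ on $A$, the formula for $x$ gives $D(x)\le d^2\log(BN)$.
\end{proof}

In particular, $L$ meets every line in an interval. A \emph{dyadic box} is a product of dyadic intervals of $[N]$. Its \emph{volume} is its cardinality divided by $N^d$. The planar description of $L$ has the following consequence.

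\begin{theorem}\label{thm:boxes}
The effective support has a partition $\mathcal Q$ into dyadic boxes with
$$\sum_{Q\in\mathcal Q}\vol(Q)^{1/2}\,\le\,(2\ell^2)^{d(d-1)} .$$
\end{theorem}

The exponent $1/2$ is the same in all dimensions. This is special to min-max closed sets.

\begin{example}
The set $\{x\in[N]^d:x_1+\dots+x_d\le dN/2\}$ is convex and monotone, but it is not min-max closed. It has order $N^{d-1}$ maximal points, and no box inside the set contains two of them. For every partition into boxes, the sum in Theorem~\ref{thm:boxes} is thus at least of order $N^{d/2-1}$. \qed
\end{example}

Total positivity also transfers regularity from the marginals to every line.

\begin{proposition}\label{prop:variation}
On the intersection of $L$ with any line, the total variation of $\log F$ is at most $C\ell$. Furthermore, $\int|f-F|\le C\ell/N$.
\end{proposition}

Theorem~\ref{thm:boxes} and Proposition~\ref{prop:variation} are proved in Appendix~\ref{app:support}.

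\section{Haar expansions on a box}\label{sec:haar}

The Haar functions of an interval are the constant $1$ and, for each dyadic subinterval $I$, the function equal to $-1$ on the left half of $I$, to $+1$ on the right half, and to $0$ elsewhere. The \emph{Haar basis} of a box consists of all products of one such function in each coordinate, normalized in $L^2$ of the uniform probability measure on the box. The scales of the factors are chosen independently. This defines an orthonormal basis, both for a dyadic box $Q\subseteq[N]^d$ and for $[0,1]^d$.

Let $|w|_0$ be the number of nonzero Haar coefficients of $w$. We measure sparsity by
\begin{equation}\label{eq:E}
\E_\lambda(u)\,=\,\sum_\psi\min\{\langle u,\psi\rangle^2,\lambda^2\}\,=\,\min_w\bigl\{\|u-w\|^2+\lambda^2|w|_0\bigr\}.
\end{equation}

\begin{definition}\label{def:tame}
An array $u$ on a dyadic box $Q$ is \emph{$K$-tame} if
\begin{enumerate}
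\item[(a)] $|u|\le K$;
\item[(b)] for each $i$ there are numbers $\mu_i(t)\ge0$, with sum at most $K$, such that $|\Delta_iu(x)|\le\mu_i(x_i)$;
\item[(c)] for $i\ne j$, the sum of $|\Delta_i\Delta_ju|$ is at most $K$ on each plane obtained by fixing the other $d-2$ coordinates.
\end{enumerate}
Only differences between points of $Q$ are considered.
\end{definition}

\begin{lemma}\label{lem:tame}
Let $K\ge1$. Let $g$ be supermodular on $Q$, with $|g|\le K$ and with total variation at most $K$ on every line. Then $g$ is $4K$-tame. If also $e^g\le B$, then $e^{pg}$ is $8BK^2$-tame for $0<p\le1$.
\end{lemma}

\begin{proof}
The difference $\Delta_ig$ is nondecreasing in the other coordinates. So $|\Delta_ig(x)|\le m_i(x_i)$, where $m_i$ is the sum of the values of $|\Delta_ig|$ on the lowest and the highest line of $Q$ in direction $i$. We have $\sum_tm_i(t)\le2K$. The numbers $\Delta_i\Delta_jg$ are nonnegative, and their sum over a plane telescopes to at most $4K$. This proves the first claim.

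For $u=e^{pg}$ we have $|u|\le B$ and $|\Delta_iu|\le Bm_i$. Consider a unit square in directions $i,j$ with lower corner $x$. Decrease the value of $g$ at its upper corner by $\Delta_i\Delta_jg(x)\ge0$. This changes $\Delta_i\Delta_ju(x)$ by at most $B\,\Delta_i\Delta_jg(x)$. The four values now come from an affine function $\tilde g$ on the solid square, with $e^{p\tilde g}\le B$. Integrating the mixed derivative of $e^{p\tilde g}$ gives
$$|\Delta_i\Delta_ju(x)|\,\le\, B\,\Delta_i\Delta_jg(x)+B\,m_i(x_i)\,m_j(x_j).$$
The sum over a plane is at most $B(4K+4K^2)\le 8BK^2$.
\end{proof}

A \emph{rectangle difference} of $u$ is the alternating sum of its values at the four corners of a two-dimensional axis-parallel rectangle. We measure the sides of the rectangle relative to those of $Q$. The following theorem is the source of the exponent $\gamma$. Its proof is in Appendix~\ref{app:haar}.

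\begin{theorem}\label{thm:haar}
Let $u$ be $K$-tame on a dyadic box $Q\subseteq[N]^d$. Then, for all $\lambda>0$ and with $b=1$,
\begin{equation}\label{eq:sparse}
\E_\lambda(u)\,\le\, C\,\ell^{2d}K^2(\lambda/K)^{2\gamma(b)} .
\end{equation}
This also holds for $b\in(1,2]$ if, in addition, every rectangle difference with sides $\eta_1,\eta_2$ is at most $K(\eta_1\eta_2)^{b/2}$ in absolute value.
\end{theorem}

Haar functions have only one vanishing moment, yet \eqref{eq:sparse} reflects smoothness of order two when $d\le4$. The reason is that a product of two nonconstant Haar factors annihilates every sum of univariate functions, and so it detects only mixed differences.

\section{An algorithm for estimating the density}\label{sec:alg}

We now assemble the boxes. The case $p=1/2$ below serves the Hellinger loss, and $p=1$ serves the $L^2$ loss.

\begin{theorem}\label{thm:approx}
Let $f\in\M_d(B)$, $p\in\{\frac12,1\}$ and $n\ge B$. Let $N$ be the power of two in $[n,2n)$. There is a step function $w$ on the grid $[N]^d$ with
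$$\|f^p-w\|^2+|w|_0/n\,\le\, C\,n^{-\rho}(\log n)^C .$$
\end{theorem}

\begin{proof}
Take the partition $\mathcal Q$ from Theorem~\ref{thm:boxes}, and let $Q\in\mathcal Q$ have volume $v$. By Propositions~\ref{prop:closure} and~\ref{prop:variation} and Lemma~\ref{lem:tame}, the restriction $u_Q$ of $F^p$ to $Q$ is $K$-tame with $K=C\ell^2\ge1$. We have $\rho\le\gamma(1)$, and trivially $\E_\lambda(u_Q)\le K^2$. So Theorem~\ref{thm:haar} implies $\E_\lambda(u_Q)\le C\ell^C\lambda^{2\rho}$ for all $\lambda>0$.

Take $\lambda^2=1/(nv)$ and multiply by $v$. By \eqref{eq:E}, there is a function $w_Q$ on $Q$, with $k_Q$ nonzero coefficients in the Haar basis of $Q$, such that
$$\int_Q(F^p-w_Q)^2+\frac{k_Q}n\,\le\, C\ell^Cn^{-\rho}v^{1-\rho}\,\le\, C\ell^Cn^{-\rho}v^{1/2}.$$
The last step uses $\rho\le1/2$. By Theorem~\ref{thm:boxes}, the sum over $Q\in\mathcal Q$ is at most $C\ell^Cn^{-\rho}$.

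Extend each $w_Q$ by zero, and let $w=\sum_Qw_Q$. The indicator of a dyadic interval is a combination of at most $\ell$ Haar functions. Hence each basis function of $Q$ is a combination of at most $\ell^d$ basis functions of the cube, and $|w|_0\le\ell^d\sum_Qk_Q$. Outside $L$ we have $w=0$ and $F^{2p}\le1/N$. Finally, $\|f^p-F^p\|^2\le B\int|f-F|\le C\ell/N$.
\end{proof}

\begin{remark}\label{rem:positive}
If also $f\ge1/B$, then $L$ is the whole grid. One box suffices, and Theorem~\ref{thm:approx} holds with $\gamma(1)$ in place of $\rho$. The slower rate of $\M_d(B)$ for $d=2,3$ thus comes entirely from the regions where $f$ is small.
\end{remark}

The partition depends on $f$, but the basis does not. An estimator therefore never has to find the effective support, and it is enough to threshold the empirical coefficients as in \cite{DJKP}.

\begin{algorithm}[h]
\caption{Estimating a bounded $\mtp$ density}\label{alg}
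\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{Samples $X_1,\dots,X_n\in[0,1]^d$ and the bound $B$.}
\Output{An estimate $\hat f$.}
Let $\Psi$ be the set of Haar basis functions whose support has volume at least $(\log n)/n$\;
For $\psi\in\Psi$ compute $\hat\theta_\psi=\frac1n\sum_k\psi(X_k)$\;
Set $\lambda=6\sqrt{B(\log n)/n}$, and let $\tilde f$ be the sum of the terms $\hat\theta_\psi\psi$ with $|\hat\theta_\psi|>2\lambda$\;
Output $\hat f=\min\{B,\max\{0,\tilde f\}\}$\;
\end{algorithm}

Each sample lies in the support of $O((\log n)^d)$ members of $\Psi$. So all coefficients are found with $O(n(\log n)^C)$ operations. The next bound is standard, and we include its proof in Appendix~\ref{app:upper}.

\begin{proposition}\label{prop:oracle}
For every density $f\le B$, Algorithm~\ref{alg} satisfies $\,\mathbb E\|\hat f-f\|^2\le C\E_\lambda(f)+C/n$.
\end{proposition}

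\section{The hardest densities}\label{sec:lower}

Our lower bounds use Assouad's lemma \cite[Theorem 2.12]{Tsybakov}, in the following form.

\begin{lemma}\label{lem:assouad}
Let $A_1,\dots,A_M$ be disjoint sets, and let $f_\omega$, for $\omega\in\{\pm1\}^M$, be densities. Assume that $f_\omega$ depends only on $\omega_k$ on $A_k$, and does not depend on $\omega$ outside these sets. Fix $p\in\{\frac12,1\}$. Suppose that $h^2(f_\omega,f_{\omega'})\le1/n$ and $\|f_\omega^p-f_{\omega'}^p\|^2\ge\delta$ whenever $\omega$ and $\omega'$ differ in exactly one position. Then every estimator satisfies $\max_\omega\mathbb E\|\hat f^p-f_\omega^p\|^2\ge cM\delta$.
\end{lemma}

There are three sources of difficulty. The first is the boundary of the support.

\begin{example}[Staircases]\label{ex:stairs}
Let $M=\lceil\sqrt n\,\rceil$, and split $[0,\frac12)$ into $M$ equal intervals. On the $k$-th interval define $\varphi_\omega$ as follows. If $\omega_k=1$, it equals $\frac12+\frac{2k-1}{4M}$. If $\omega_k=-1$, it equals $\frac12+\frac{k-1}{2M}$ on the left half and $\frac12+\frac k{2M}$ on the right half. Set $\varphi_\omega=1$ on $[\frac12,1]$.

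The function $\varphi_\omega$ is nondecreasing, so the set $\{x:x_2\le\varphi_\omega(x_1)\}$ is min-max closed. Its volume is $7/8$ for every $\omega$. The uniform density $f_\omega$ on this set is $\mtp$, and its marginals are monotone with values in $[\frac47,\frac87]$. Hence $f_\omega\in\M_d(2)$. Changing one sign changes the set by volume $1/(8M^2)$. So Lemma~\ref{lem:assouad} applies with $\delta=1/(7M^2)$, and it gives the lower bound $c\,n^{-1/2}$. \qed
\end{example}

The second source explains the transition at $d=4$. Let $\phi$ be convex. All mixed derivatives of $\phi(x_1+\dots+x_d)$ equal $\phi''$, and they can be large in a thin layer. Inside that layer, supermodularity tolerates \emph{every} perturbation whose second derivatives are a small multiple of $\phi''$. Convexity would not, because the Hessian has rank one. A single layer of width $\tau$ holds about $\tau^{1-d}$ independent bumps of height $\tau$. For $d>4$ these are harder to estimate than bumps of height $\tau^2$ spread over the whole cube. Appendix~\ref{app:lower} makes this precise.

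\begin{proposition}[Layers]\label{prop:layers}
Let $\beta\ge1$ and $0<\beta'\le\beta$. For both losses, the minimax risk over $\Ho_d(\beta',B)$ is at least $c\,n^{-(\beta+2)/(2\beta+d)}$ if $\beta\le2$, and at least $c\,n^{-2\beta/(2\beta+d)}$ if $\beta\ge2$. Here $c$ may also depend on $\beta'$.
\end{proposition}

The third source is a rough marginal.

\begin{example}[One variable]\label{ex:one}
A density that depends only on $x_1$ is $\mtp$. Let $\zeta\ne0$ be smooth, with compact support in $(0,1)$ and integral zero. Put $M=\lceil n^{1/(2\beta+1)}\rceil$ and
$$f_\omega(x)=1+\kappa M^{-\beta}\sum_{k=1}^M\omega_k\,\zeta(Mx_1-k+1).$$
For a small constant $\kappa$, these densities lie in $\Ho_d(\beta,B)$, and Lemma~\ref{lem:assouad} applies with $\delta=cM^{-2\beta-1}$. We obtain the familiar lower bound $c\,n^{-2\beta/(2\beta+1)}$. \qed
\end{example}

The bound $f\le B$ cannot be dropped from Theorem~\ref{thm:main}, even for copulas.

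\begin{example}[Unbounded densities]
Place $M=2n$ half-open cubes of side $1/M$ along the diagonal, and give each mass $1/M$. Spread this mass uniformly, either over the cube or over its two diagonal subcubes of half the side. All these densities have uniform marginals. They are $\mtp$, because points in different boxes of the support are comparable. Changing one choice moves the density by a squared Hellinger distance between $1/(2M)$ and $2/M$. By Lemma~\ref{lem:assouad}, the minimax risk over all $\mtp$ copula densities does not tend to zero. \qed
\end{example}

\section{Discussion}\label{sec:disc}

We have determined the minimax exponents for totally positive densities in every dimension, with and without smoothness. For $\M_d(B)$ the rate is governed by the support when $d<4$, and by thin layers in the interior when $d>4$. The support never costs more than $n^{-1/2}$, up to logarithms, because a min-max closed set is built from planar curves. Convex supports, in contrast, dictate the log-concave rate in high dimensions.

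Several questions remain. Our upper and lower bounds differ by a power of $\log n$ whose exponent grows with $d$, and we do not know the correct power. The estimator that we use for Hellinger loss lies in the model, but it is not efficiently computable. Algorithm~\ref{alg} is fast, but its guarantee is for $L^2$ loss and its output need not be $\mtp$. It would be useful to have one estimator with both virtues. It is also natural to ask in which dimensions the binned maximum likelihood estimator of \cite{HMRR2} attains these rates.

\appendix

\section{Proofs of results in Section 2}\label{app:support}

Call a family of dyadic rectangles in $[N]^2$ a \emph{matching} if they are translates of each other, their first sides are pairwise disjoint, and their second sides are pairwise disjoint. The next lemma rests on the usual comparison of two integers by their binary digits.

\begin{lemma}\label{lem:matching}
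If $\varphi:[N]\to[N]$ is nondecreasing, then $\{(s,t):s\le\varphi(t)\}$ has a partition into dyadic rectangles that form at most $2\ell^2$ matchings.
\end{lemma}

\begin{proof}
The points with $s=\varphi(t)$ are partitioned by the rectangles $\{s\}\times\varphi^{-1}(s)$. If $s<\varphi(t)$, let $I$ be the smallest dyadic interval containing both numbers. Then $s$ lies in its left half $I^-$, and $\varphi(t)$ lies in its right half $I^+$. So these points are partitioned by the rectangles $I^-\times\varphi^{-1}(I^+)$.

We obtain $\ell$ families, one for equality and one for each length of $I$. Within a family, the first sides are disjoint dyadic intervals of equal length, and the second sides are disjoint intervals. Split each second side into its maximal dyadic subintervals. There are at most two of each length. Sorting the pieces by their length, and by whether they come first or second, divides each family into at most $2\ell$ matchings.
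\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Apply Lemma~\ref{lem:matching} to each $\varphi_{ij}$. Choose one rectangle for each ordered pair $(i,j)$, and consider the set of $x$ such that every $(x_i,x_j)$ lies in its rectangle. By Proposition~\ref{prop:closure}, the nonempty sets of this kind partition $L$. Dyadic intervals that meet are nested. Hence each such set is a dyadic box, and its $i$-th side is the shortest of the intervals that constrain $x_i$.

Fix one matching for each ordered pair. There are at most $(2\ell^2)^{d(d-1)}$ ways to do this. It suffices to show that $\sum\vol(Q)^{1/2}\le1$ over the boxes that arise from the fixed matchings.

All these boxes have the same relative side lengths $\eta_1,\dots,\eta_d$. For each $i$, fix a matching that supplies the shortest interval for $x_i$. It belongs to a pair formed by $i$ and another index $\sigma(i)\ne i$. The $i$-th side of a box is one side of a rectangle in this matching, and the $\sigma(i)$-th side of the box is contained in the other side of that rectangle. These other sides are pairwise disjoint. Therefore \emph{side $\sigma(i)$ of the box determines side $i$}.

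The map $\sigma$ has no fixed points, so each of its cycles has length at least two. On each cycle pick an index $k$ with $\eta_k$ maximal. Every orbit of $\sigma$ reaches one of the picked indices, so the picked sides determine the box. Side $k$ has at most $1/\eta_k\le(\eta_k\eta_{\sigma(k)})^{-1/2}$ possible positions. The pairs $\{k,\sigma(k)\}$ are disjoint, and all $\eta_i\le1$. So the number of boxes is at most $(\eta_1\cdots\eta_d)^{-1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:variation}]
Consider a line in direction $i$, with the other coordinates fixed at $y\in[N]^{d-1}$. Suppose it meets $L$ in the points $(t,y)$ with $t_0\le t\le t_1$. Let
$$P_t(z)=\frac{F(t,z)}{N^{d-1}F_i(t)}$$
be the conditional distribution of the other coordinates, and let $U=\{z:z\ge y\}$. For $z\in U$, inequality \eqref{eq:mtp} gives $F(t+1,y)F(t,z)\le F(t,y)F(t+1,z)$. Summing over $U$, we find for $t_0\le t<t_1$ that
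$$\frac{P_{t+1}(y)}{P_t(y)}\,\le\,\frac{P_{t+1}(U)}{P_t(U)} .$$
The right side is at least $1$. This follows from the four functions theorem with $g_1=F(t,\cdot)1_U$, $g_2=F(t+1,\cdot)$, $g_3=F(t,\cdot)$ and $g_4=F(t+1,\cdot)1_U$. Hence the positive increments of $t\mapsto\log P_t(y)$ sum to at most
$$\log\frac{P_{t_1}(U)}{P_{t_0}(U)}\,\le\,\log\frac1{P_{t_0}(y)}\,\le\, d^2\log(BN)+(d-1)\log N,$$
by Proposition~\ref{prop:closure} and \eqref{eq:marg}. Using \eqref{eq:marg} again, the positive increments of $\log F(t,y)$ sum to at most $C\ell$. The total variation is at most twice this sum plus the oscillation, which is at most $d^2\log(BN)$. This proves the first claim.

It follows that $F1_L$ has total variation at most $BC\ell+2B$ on every line. The remainder of $F$ has variation at most $2$, since its values lie in $[0,1/N]$. So $F$ has variation at most $C\ell$ on every line.

Write $F^{(N)}$ for $F$, and let $E_i$ be the operator that averages over dyadic pairs of cells in direction $i$. Then $\int|F^{(N)}-E_iF^{(N)}|\le C\ell/N$. The $E_i$ are contractions in $L^1$, and $F^{(N/2)}=E_1\cdots E_dF^{(N)}$. Thus $\int|F^{(N)}-F^{(N/2)}|\le C\ell/N$. Apply this to $2N,4N,8N,\dots$ and add. Since the cell averages converge to $f$ in $L^1$, the second claim follows.
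\end{proof}

\section{Proof of Theorem 3.3}\label{app:haar}

By scaling we may assume $K=1$. Let $\chi$ be a product of Haar functions before normalization. It takes the values $\pm1$ on a box $I_1\times\dots\times I_d$ of relative volume $v$. Call direction $i$ \emph{active} if the $i$-th factor is not constant. Let $a_\chi$ be the mean of $u\chi$ over this box, so that the Haar coefficient is $a_\chi\sqrt v$.

Write $\mu_i(I)$ for the sum of $\mu_i$ over the steps inside $I$. Pairing each point in the left half of $I_i$ with its translate in the right half shows that
\begin{equation}\label{eq:one}
|a_\chi|\le\mu_i(I_i)\quad\text{if $i$ is active.}
\end{equation}
If $i\ne j$ are both active, then $4a_\chi$ is a signed average of rectangle differences inside $I_i\times I_j$. Hence
\begin{equation}\label{eq:two}
|a_\chi|\,\le\,\operatorname*{mean}_{z\in\prod_{k\ne i,j}I_k}\ \sum|\Delta_i\Delta_ju(\cdot,\cdot,z)| ,
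\end{equation}
where the sum is over the unit squares inside $I_i\times I_j$.

\smallskip\noindent\emph{Grouping the coefficients.} For an active direction $i$, let $2^{-s_i}$ be the relative length of $I_i$. Let $t_i$ be the largest integer in $\{0,\dots,s_i\}$ with $\mu_i(I_i)\le2^{-t_i}$. For an inactive direction put $s_i=t_i=0$. Group the functions $\chi$ by their set of active directions and by the vectors $s$ and $t$. There are at most $\ell^{2d}$ groups, and we bound the contribution of one group to $\E_\lambda(u)$.

Within a group there are at most $2^{t_i+1}$ choices for $I_i$. This is clear if $t_i=s_i$. Otherwise the choices are disjoint intervals with $\mu_i(I_i)>2^{-t_i-1}$.

Relabel the directions so that $t_1\ge t_2\ge\dots\ge t_d$, and set
$$T=t_1+\dots+t_d,\qquad \delta=2^{-(t_1+t_2)/2}.$$
Then $2^T\le\delta^{-d}$ and $v\le2^{-T}$, and the group has at most $2^{T+d}$ members. We claim that
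\begin{equation}\label{eq:claims}
\max_\chi|a_\chi|\le\delta^b\qquad\text{and}\qquad\sum_\chi|a_\chi|\le2^{T+d}\delta^2 .
\end{equation}
In all cases $|a_\chi|\le2^{-t_1}$, by \eqref{eq:one} if $t_1>0$ and by Definition~\ref{def:tame}(a) if $t_1=0$. If $t_2=0$, then $2^{-t_1}=\delta^2$, and both claims follow.

Suppose $t_2>0$. Then directions $1$ and $2$ are active. The first claim holds for $b=1$ because $2^{-t_1}\le\delta$. For $b>1$, the hypothesis on rectangle differences gives $|a_\chi|\le2^{-b(s_1+s_2)/2}\le\delta^b$. For the second claim, fix $I_3,\dots,I_d$ and sum \eqref{eq:two} over the disjoint rectangles $I_1\times I_2$. The result is at most $1$ by Definition~\ref{def:tame}(c). There are at most $2^{T-t_1-t_2+d}$ choices for $I_3,\dots,I_d$. This proves \eqref{eq:claims}.

\smallskip\noindent\emph{Summing over a group.} We bound $\min\{va_\chi^2,\lambda^2\}$ in three ways: by $\lambda^2$, by $\lambda\sqrt v\,|a_\chi|$, and by $v\delta^b|a_\chi|$. With \eqref{eq:claims}, the group contributes at most
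$$2^d\,\min\bigl\{\ \lambda^2\delta^{-d},\ \ \lambda\,\delta^{2-d/2},\ \ \delta^{2+b}\ \bigr\}.$$
For $d\le4$, use the first term if $\delta\ge\lambda^{2/(d+4)}$ and the second otherwise. Both give $\lambda^{8/(d+4)}$. For $d\ge4$, use the second term if $\delta\ge\lambda^{2/(2b+d)}$ and the third otherwise. Both give $\lambda^{2(b+2)/(2b+d)}$. In each case this is $\lambda^{2\gamma(b)}$. Adding over the groups proves \eqref{eq:sparse}. \qed

\section{Proof of Proposition 5.3}\label{app:lower}

Minimax risks are nonincreasing in $n$, so we may assume that $\tau=n^{-1/(2\beta+d)}\le1/4$. Let $\alpha=\min\{\beta,2\}$. Let $J$ be the union of the intervals
$$\bigl[\,d/2+k\tau^{\alpha-1},\ d/2+k\tau^{\alpha-1}+\tau\,\bigr],\qquad k\in\mathbb Z .$$
Thus $J=\mathbb R$ when $\alpha=2$. For a small constant $\kappa>0$, define $\phi$ on $[0,d]$ by $\phi(0)=\phi'(0)=0$ and $\phi''=\kappa\tau^{\alpha-2}1_J$.

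On an interval of length $t\le d$, the function $\phi'$ increases by at most
$$\kappa\min\{t\tau^{\alpha-2},\ t+2\tau^{\alpha-1}\}\,\le\, C\kappa\,t^{\alpha-1}.$$
Here the first term is used for $t\le\tau$ and the second for $t\ge\tau$. For $\beta\ge2$ the function $\phi$ is a quadratic. So in all cases the density $f_0$ proportional to $\exp\phi(x_1+\dots+x_d)$ satisfies $\|f_0-1\|_\beta\le C\kappa$.

Tile $[0,1]^d$ by cubes of side $\eta=1/\lceil3d/\tau\rceil$. Let $S$ be the set of points whose coordinate sum lies in the middle third of one of the intervals that make up $J$. At least $\tau^{1-\alpha}/4$ of these intervals lie in $[d/2,(d+1)/2]$, where the density of the coordinate sum is bounded below. Hence $\vol(S)\ge c\tau^{2-\alpha}$. The coordinate sum varies by at most $\tau/3$ on a tile. So there are $M\ge c\tau^{2-\alpha-d}$ tiles on which it stays in $J$. Let $z_1,\dots,z_M$ be their lower corners.

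Fix a smooth function $\zeta\ne0$ with compact support in $(0,1)^d$ and integral zero. For a constant $0<\kappa'\le\kappa$, set
$$f_\omega=f_0+\xi_\omega,\qquad \xi_\omega(x)=\kappa'\tau^\beta\sum_{k=1}^M\omega_k\,\zeta\bigl((x-z_k)/\eta\bigr).$$
The bumps have disjoint supports and $\eta$ is of order $\tau$, so $\|\xi_\omega\|_\beta\le C\kappa'$. For small $\kappa$ we get $f_\omega\ge1/2$ and $\|f_\omega\|_{\beta'}\le2$.

Next we check total positivity. For $i\ne j$ we have, almost everywhere,
$$f_\omega^2\,\partial_i\partial_j\log f_\omega\,=\,f_\omega\,\partial_i\partial_jf_\omega-\partial_if_\omega\,\partial_jf_\omega .$$
Outside the chosen tiles this equals $f_0^2\phi''\ge0$. On a chosen tile, the terms without $\xi_\omega$ give $f_0^2\kappa\tau^{\alpha-2}$. The other terms are at most $C\kappa'\tau^{\alpha-2}$ in absolute value, because
$$|\xi_\omega|+|\nabla\xi_\omega|\le C\kappa',\quad|\partial_i\partial_j\xi_\omega|\le C\kappa'\tau^{\alpha-2},\quad f_0+|\nabla f_0|\le C,\quad|\partial_i\partial_jf_0|\le C\tau^{\alpha-2}.$$
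So the expression is nonnegative once $\kappa'/\kappa$ is a small enough constant. The function $\log f_\omega$ has a Lipschitz gradient, and its mixed derivatives are nonnegative almost everywhere. It is therefore supermodular, and $f_\omega\in\Ho_d(\beta',B)$.

Changing one sign changes $f_\omega$ by an amount of order $\kappa'^2\tau^{2\beta+d}=\kappa'^2/n$, in both squared distances. For small $\kappa'$, Lemma~\ref{lem:assouad} gives the lower bound $cM\tau^{2\beta+d}\ge c\tau^{2\beta+2-\alpha}$. This equals $c\tau^{\beta+2}$ for $\beta\le2$ and $c\tau^{2\beta}$ for $\beta\ge2$. \qed

\section{Proofs of Theorems 1.1 and 1.2}\label{app:upper}

We use two classical results.
\begin{itemize}
\item (Le Cam \cite{LeCam}, Birg\'e \cite{Birge}.) If $n\varepsilon^2\ge1$ and a class of densities is covered by $\exp(n\varepsilon^2)$ Hellinger balls of radius $\varepsilon$, then some estimator with values in the class has Hellinger risk $\mathbb E\,h^2\le C\varepsilon^2$ throughout the class.
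\item (Kolmogorov and Tikhomirov \cite{KT}.) A ball of the norm $\|\cdot\|_\beta$ on $[0,1]^k$ is covered by $\exp(C\varepsilon^{-k/\beta})$ sup-norm balls of radius $\varepsilon$, for $0<\varepsilon\le1$.
\end{itemize}
For densities bounded by $B$ we have $\|f-g\|^2\le4Bh^2(f,g)$. So the first result bounds the $L^2$ risk as well. In proving upper bounds we may assume that $n$ is large.

\begin{lemma}\label{lem:cover}
Let $N\le n^C$ and $\varepsilon^2\ge1/n$. Let $\mathcal U$ be a set of functions with $\|u\|\le C$. Suppose that each $u\in\mathcal U$ admits a step function $w$ on $[N]^d$ with $\|u-w\|^2+|w|_0/n\le\varepsilon^2$. Then $\mathcal U$ is covered by $\exp(Cn\varepsilon^2\log n)$ balls of radius $2\varepsilon$ in $L^2$.
\end{lemma}

\begin{proof}
Replace $w$ by the projection of $u$ onto the basis functions that occur in $w$. There are at most $n\varepsilon^2$ of them, and the coefficients are bounded by $C$. Rounding the coefficients to multiples of $1/n$ moves the function by at most $\varepsilon$. At most $(CnN^d)^{n\varepsilon^2}$ functions arise in this way.
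\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:oracle}]
Let $\theta_\psi=\langle f,\psi\rangle$. For $\psi\in\Psi$, the variable $\psi(X_1)$ has variance at most $B$ and absolute value at most $\sqrt{n/\log n}$. Bernstein's inequality gives
$$\mathbb P\bigl(|\hat\theta_\psi-\theta_\psi|>\lambda\bigr)\,\le\,2\exp\Bigl(-\frac{36B\log n}{2B+8\sqrt B}\Bigr)\,\le\,2n^{-3}.$$
Since $|\Psi|\le Cn(\log n)^d$, all deviations are at most $\lambda$ outside an event of probability $C/n$. On that exceptional event the loss is at most $B^2$.

Suppose all deviations are at most $\lambda$. If $\psi$ is kept, then $|\theta_\psi|>\lambda$ and its squared error is at most $\lambda^2$. If $\psi\in\Psi$ is discarded, then its squared error is $\theta_\psi^2\le9\lambda^2$. If $\psi\notin\Psi$, then its squared error is $\theta_\psi^2\le B^2(\log n)/n\le B\lambda^2$. In each case the squared error is at most $(9+B)\min\{\theta_\psi^2,\lambda^2\}$. Truncating to $[0,B]$ does not increase the loss.
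\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:approx} with $p=1/2$, Lemma~\ref{lem:cover} applies to $\{\sqrt f:f\in\M_d(B)\}$ with $\varepsilon^2=Cn^{-\rho}(\log n)^C$. Choose a member of the class in each ball that meets it, and double the radius. The result of Le Cam and Birg\'e now gives the upper bound for both losses.

By Theorem~\ref{thm:approx} with $p=1$ and by \eqref{eq:E}, the threshold $\lambda$ of Algorithm~\ref{alg} satisfies $\E_\lambda(f)\le Cn^{-\rho}(\log n)^C$. With Proposition~\ref{prop:oracle}, this proves the claim about the algorithm.

Example~\ref{ex:stairs} gives the lower bound $c\,n^{-1/2}$. The marginals of a density in $\Ho_d(1,B)$ are $B$-Lipschitz and at least $1/B$. Hence $\Ho_d(1,B)\subseteq\M_d(B)$, and Proposition~\ref{prop:layers} with $\beta=\beta'=1$ gives the lower bound $c\,n^{-3/(d+2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
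We begin with the lower bounds. For $\beta\ge2$, use Proposition~\ref{prop:layers}. For $\beta\le2$, put $b=\max\{\beta,1\}$ and apply that proposition twice, with smoothness $2$ and with smoothness $b$. This gives $c\,n^{-\gamma(b)}$. For $\beta\le1$, add the bound from Example~\ref{ex:one}.

For $\beta\ge2$, the upper bound follows from the two classical results alone, since $h(f,f')\le\sqrt B\,\|f-f'\|$ on the class.

Let $\beta<2$ and $\beta_0=\min\{\beta,1\}$. For $f\in\Ho_d(\beta,B)$, the function $g=\log f$ is supermodular and $\|g\|_\beta\le C$. Let $N$ be a power of two of order $n^{1/\beta_0}$, and let $G$ be the array of values of $g$ at the centers of the cells. As a step function, $G$ is within $C/n$ of $g$ in sup-norm. Let $G_i$ be the restriction of $G$ to the line through $(1,\dots,1)$ in direction $i$, and write
$$G(x)\,=\,u(x)+\sum_{i=1}^dG_i(x_i).$$
The array $u$ is supermodular and bounded by $C$. Supermodularity of $G$ gives $\Delta_iu\ge0$, so $u$ has variation at most $C$ on every line. By Lemma~\ref{lem:tame}, it is $C$-tame.

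The rectangle differences of $u$ are those of $g$. If $\beta>1$, then one with sides $\eta_1,\eta_2$ is bounded by both $C\eta_1\eta_2^{\beta-1}$ and $C\eta_2\eta_1^{\beta-1}$, and hence by their geometric mean $C(\eta_1\eta_2)^{\beta/2}$. So in all cases Theorem~\ref{thm:haar} yields
$$\E_{1/\sqrt n}(u)\le C\,n^{-\gamma(b)}(\log n)^C.$$
By Lemma~\ref{lem:cover}, the arrays $u$ are covered by $\exp(n\varepsilon_1^2)$ balls of radius $\varepsilon_1$ in $L^2$, with $\varepsilon_1^2=Cn^{-\gamma(b)}(\log n)^C$.

Each $G_i$ samples a univariate function whose $\beta_0$-H\"older norm is at most $C$. So the sums $\sum_iG_i$ are covered by $\exp(n\varepsilon_2^2)$ balls of radius $\varepsilon_2$, with $\varepsilon_2^2=Cn^{-2\beta_0/(2\beta_0+1)}$. When $\beta\ge1$ this exponent is $2/3\ge\gamma(b)$. Hence $\varepsilon_1^2+\varepsilon_2^2\le Cn^{-r}(\log n)^C$ in all cases.

Finally, $h(f,f')\le\sqrt B\,\|\log f-\log f'\|$ on the class. Combining the two covers gives a Hellinger cover of $\Ho_d(\beta,B)$ by $\exp(n\varepsilon^2)$ balls of radius $\varepsilon=C(\varepsilon_1+\varepsilon_2)$. The result of Le Cam and Birg\'e completes the proof.
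\end{proof}

\end{document}
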